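# Non-orientable moduli of sheaves on a projective Calabi–Yau fourfold, and the vanishing of odd-dimensional virtual classes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a simply connected projective Calabi–Yau fourfold with holonomy SU(4) that has non-orientable moduli spaces of stable sheaves, of surfaces, and of stable vector bundles. So the orientations required by Donaldson–Thomas theory need not exist on a compact fourfold. We also prove that the Borisov–Joyce class of an oriented projective moduli space of stable sheaves vanishes integrally whenever its dimension is odd. This fails for general (−2)-shifted symplectic derived schemes.

## 1. Introduction

A *Calabi–Yau fourfold* is a smooth connected complex projective fourfold $X$ with a trivialization of $\omega_X$. A *family* on $X$ is a perfect complex $\mathcal F$ on $X\times S$, with $S$ quasi-projective.

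Serre duality puts a nondegenerate quadratic form on the line bundle $\det R\mathrm{Hom}_X(\mathcal F,\mathcal F)$ over $S$. The vectors of square one form a double cover of $S$, with class $w_1(\mathcal F)\in H^1(S,\mathbb Z/2)$. An *orientation* is a section of this cover. The virtual classes of Borisov–Joyce [BJ] and Oh–Thomas [OT1] require an orientation. So do their reduced and cosection localized versions [KP, BKP, Sa].

### Existence of orientations

Following partial results of Cao–Leung [CL], Cao–Gross–Joyce [CGJ, Cor. 1.17] stated that orientations always exist. Joyce–Upmeier [JU] found an error in the proof: the underlying gauge-theoretic statement fails on the non-Kähler manifold SU(3). They proved orientability under the hypothesis

$$\int_X\bar\alpha\cup \mathrm{Sq}^2\bar\alpha=0\quad\text{for all }\alpha\in H^3(X,\mathbb Z).\tag{$*$}$$

Karpov [Ka] removed this hypothesis for Pandharipande–Thomas pairs on curves, and gave a non-orientable example on a *noncompact* fourfold. To our knowledge the projective case has remained open. We settle it.

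**Theorem A.** *There is a simply connected Calabi–Yau fourfold $X$, with $H^p(\mathcal O_X)=0$ for $0<p<4$, such that the following hold for every polarization.*

1. *Some moduli space of stable sheaves on $X$ has a non-orientable connected component isomorphic to an abelian surface. Its obstruction bundle is $\mathcal O\oplus\mathcal O\oplus\eta$, where $\eta$ is a line bundle of order exactly two.*
2. *Some Hilbert scheme of surfaces in $X$ is non-orientable. So are the corresponding moduli spaces of $\mathrm{PT}_q$ pairs of [BKP].*
3. *For every $r\ge4$, some moduli space of slope-stable vector bundles of rank $r$ on $X$ is non-orientable.*
4. *No connected component of the stack of perfect complexes on $X$ is orientable.*

Thus the unconditional statement of [CGJ, Cor. 1.17] is false, and $(*)$ fails on a compact manifold with holonomy SU(4).

### Odd virtual dimension

Oh–Thomas [OT2] proved that the Borisov–Joyce class is 2-torsion when the real virtual dimension $\mathrm{vd}$ is odd. Savvas [Sa, Remark 5.5] asked whether such torsion classes can be nonzero.

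**Theorem B.**

1. *Let $M$ be an oriented projective moduli space of stable sheaves on any Calabi–Yau fourfold. If $\mathrm{vd}$ is odd, then $[M]^{\rm vir}_{BJ}=0$ in $H_{\rm vd}(M,\mathbb Z)$. The same holds for oriented moduli spaces of $\mathrm{PT}_q$ pairs.*
2. *There is an oriented projective $(-2)$-shifted symplectic derived scheme with $\mathrm{vd}=5$ and nonzero Borisov–Joyce class.*

Section 3 also treats reduced and localized classes.

### Method

The complex $R\mathrm{Hom}(F,F)$ on $S$ is the restriction to the diagonal of $R\mathrm{Hom}(F,F')$ on $S\times S$. Serre duality gives the latter a Real structure in the sense of Atiyah [At]. This has the following consequences.

For $\lambda\in H_1(S,\mathbb Z)$, use the slant product to define

$$\xi_j=\mathrm{ch}_j(\mathcal F)/\lambda\in H^{2j-1}(X,\mathbb Q),\qquad \xi=\sum\xi_j,\qquad \xi^\vee=\sum(-1)^j\xi_j .$$

**Theorem C.** *Let $\mathcal F$ be a family on a Calabi–Yau fourfold $X$.*

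1. *$\langle w_1(\mathcal F),\lambda\rangle\equiv\int_X\xi^\vee\xi\,\mathrm{td}(X)\pmod 2$. In particular, every family is orientable if $b_3(X)=0$, whatever the torsion in $H^3(X,\mathbb Z)$.*
2. *If an orthogonal bundle $V$ models $\mathcal F$ in the sense of §2, then all Stiefel–Whitney classes of its real form are reductions of integral classes.*

Part (1) overlaps with the bordism calculations of [JU], but our proof is independent of them.

The fourfold in Theorem A is a resolved quotient of a Debarre system [De] by an anti-symplectic involution. The essential step is to twist a natural involution by a line bundle coming from complex multiplication. As in Karpov's noncompact example, the construction starts from $\mathbb C/\mathbb Z[i]$ and the sheaves lie on a singular divisor.

## 2. The Real structure on the Ext complex

An orthogonal bundle $V$ splits topologically as $V^+\oplus iV^+$, where the form is positive definite on the real bundle $V^+$. Write $v^+$ for the first component of $v$. A nonzero isotropic vector has $v^+\neq0$.

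Let $\iota$ exchange the factors of $S\times S$. A *Real bundle* on $S\times S$ is a topological complex vector bundle $U$ with an antilinear involution covering $\iota$. Its fixed vectors form a real bundle $U_{\mathbb R}$ on the diagonal $\Delta\cong S$.

Suppose $U$ has a nondegenerate pairing $b:U\otimes\iota^*U\to\mathcal O$ that is symmetric, meaning $b_x(u,v)=b_{\iota x}(v,u)$. Then $U$ is a Real bundle. To see this, choose a Hermitian metric $h$ and define an antilinear map $J$ by $b(u,v)=h(u,Jv)$. Symmetry gives $h(u,J^2u')=h(Ju',Ju)$, so $J^2$ is positive Hermitian. Hence $J(J^2)^{-1/2}$ is an antilinear involution. The form $b$ is positive definite on its fixed vectors, so $U_{\mathbb R}=(U|_\Delta)^+$.

The next lemma is a form of the classical congruence between the numbers of real and complex solutions of real equations.

**Lemma 2.1.** *For a Real bundle $U$ and $z\in H_k(S,\mathbb Z/2)$,*

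$$\langle w_k(U_{\mathbb R}),z\rangle=\langle c_k(U),z\times z\rangle\quad\text{in }\mathbb Z/2 .$$

*Consequently every $w_k(U_{\mathbb R})$ is the reduction of an integral class.*

*Proof.* By Thom's theorem, $z$ is represented by a map from a closed smooth $k$-manifold. Pulling back, we may assume that $S$ is this manifold and $z=[S]$.

Any section of $U_{\mathbb R}$ extends to an equivariant section of $U$, by averaging. Away from $\Delta$ the involution is free, so there we can perturb equivariantly to achieve transversality. If $\operatorname{rk}U>k$, this produces a nowhere vanishing equivariant section, which splits off a trivial Real line bundle. If $\operatorname{rk}U<k$, we add trivial summands. So assume $\operatorname{rk}U=k$.

Choose a transverse section of $U_{\mathbb R}$. Near each zero, choose coordinates $(x,y)\in\mathbb R^k\times\mathbb R^k$ with $\iota(x,y)=(x,-y)$, and a Real trivialization, in which the section is $x$. Extend it there as $x+iy$. Then extend it globally as a transverse equivariant section. The zeros off $\Delta$ come in pairs, and counting zeros proves the formula.

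If $z\in H_k(S,\mathbb Z)$ is torsion, so is $z\times z$, and the integral class $c_k(U)$ vanishes on it. Thus $w_k(U_{\mathbb R})$ vanishes on the torsion of $H_k(S,\mathbb Z)$. By the universal coefficient theorem it lifts to $H^k(S,\mathbb Z)$. ∎

Given a family $\mathcal F$, let $\mathcal F_1,\mathcal F_2$ be its two pullbacks to $X\times S\times S$, and set

$$\mathbb E=R\mathrm{pr}_{S\times S*}\,R\mathcal Hom(\mathcal F_1,\mathcal F_2)[2].$$

Composition, trace and the volume form give a pairing $\mathbb E\otimes\iota^*\mathbb E\to\mathcal O$. It is nondegenerate by Serre duality, and symmetric by graded cyclicity of the trace.

### Proof of Theorem C(1)

We may assume that $S$ is connected. The line bundle $\det\mathbb E$ inherits a symmetric pairing. The orientation cover is the unit sphere bundle of $(\det\mathbb E)_{\mathbb R}$. Lemma 2.1 gives

$$\langle w_1(\mathcal F),\lambda\rangle\equiv\langle c_1(\mathbb E),\lambda\times\lambda\rangle\pmod 2.\tag{2.1}$$

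For two families with homology classes $\lambda,\lambda'$, Riemann–Roch [BFM] gives

$$\langle c_1(R\mathrm{Hom}_X(\mathcal F,\mathcal F')),\lambda\times\lambda'\rangle=\pm(\xi,\xi'),\qquad(\xi,\xi'):=\int_X\xi^\vee\xi'\,\mathrm{td}(X).$$

This proves the formula, and shows that $(\xi,\xi')$ is an integer. If $b_3=0$, hard Lefschetz and Poincaré duality give $H^{\rm odd}(X,\mathbb Q)=0$, so $\xi=0$. ∎

**Corollary 2.2.** *If $b_1(X)=0$, then $\langle w_1(\mathcal F),\lambda\rangle$ depends only on $\xi_2\in H^3(X,\mathbb Q)$ up to sign.*

*Proof.* Here $\xi=\xi_2+\xi_3$, so $(\xi,\xi')=\int_X(\xi_2\xi_3'+\xi_2'\xi_3)$ is symmetric. If $\xi_2'=\pm\xi_2$, then

$$0=(\xi\mp\xi',\xi\mp\xi')\equiv(\xi,\xi)+(\xi',\xi')\pmod2.\qquad∎$$

### Proof of Theorem C(2)

We use two results of Balmer [Ba]:

- Sublagrangian reduction preserves the Witt class of a symmetric complex.
- For an idempotent complete exact category with duality in which 2 is invertible, the natural map from its Witt group to that of its bounded derived category is an isomorphism.

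We say that an orthogonal bundle $V$ on $S$ *models* $\mathcal F$ if $V$ and $\mathbb E|_\Delta$ have the same Witt class, up to trivial orthogonal bundles.

The main example is the middle term of a self-dual resolution $[V_0\to V\to V_0^\vee]$ of the obstruction theory of a fine moduli space [OT1, §4]. Indeed, $V$ is a sublagrangian reduction of this complex. The complex itself is either the sublagrangian reduction of $\mathbb E|_\Delta$ along $\mathrm{id}:\mathcal O[2]\to\mathbb E|_\Delta$ or, for pairs, the trace-free summand. The complement of that summand is constant.

Now apply Balmer's isomorphism to vector bundles on $S\times S$ with the duality $U\mapsto\iota^*U^\vee$. It shows that $\mathbb E$ is Witt equivalent to a vector bundle $U$ with a symmetric pairing. Restrict to $\Delta$ and apply the isomorphism on $S$. Up to trivial summands, we obtain

$$V\perp H\cong U|_\Delta\perp H',$$

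where $H,H'$ have Lagrangian subbundles $\Lambda,\Lambda'$.

The projection $\Lambda\to H^+$ is an isomorphism of real bundles, and likewise for $\Lambda'$. Hence

$$w(V^+)=w(U_{\mathbb R})\,c(\Lambda')\,c(\Lambda)^{-1}\pmod 2.$$

The right side has an integral lift by Lemma 2.1. ∎

## 3. Odd virtual dimension

**Lemma 3.1.** *Let $T$ be an integral quasi-projective variety and $V$ an oriented orthogonal bundle of odd rank on $T$. Suppose all $w_k(V^+)$ have integral lifts. Then for every algebraic isotropic section $s$,*

$$e(V^+,s^+)\cap[T]=0\quad\text{in }H^{BM}_*(Z(s),\mathbb Z).$$

*Proof.* The Euler class of an oriented real bundle of rank $2m+1$ is the integral Bockstein of $w_{2m}$ [St, §38]. It therefore vanishes if $w_{2m}$ has an integral lift. This settles the case $s=0$.

Otherwise, blow up $Z(s)$, as in [KP]. By the projection formula it suffices to work on the blowup. There $s$ is a section of an isotropic line subbundle $L\subset V$.

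The projection $L\to V^+$ is injective. So $V^+\cong L\oplus V'$ as real bundles, with $s^+=(s,0)$. The bundle $V'$ is oriented of odd rank, and $w(V')=w(V^+)(1+c_1(L))^{-1}$ has an integral lift. Hence $e(V')=0$, and

$$e(V^+,s^+)=e(L,s)\,e(V')=0.\qquad∎$$

We use the following description of the virtual class, due to Oh–Thomas [OT1, §4], [OT2, §7]. An oriented projective $(-2)$-shifted symplectic scheme $M$ has a self-dual resolution with oriented middle term $V$, and an algebraic isotropic cone $C\subset V$. With integer coefficients, the Borisov–Joyce class is the intersection of $C$ with $iV^+$. Equivalently, if $\tau$ is the tautological section of $V$ over $C$,

$$[M]^{\rm vir}_{BJ}=\pm\, e(V^+,\tau^+)\cap[C]\in H_{\rm vd}(M,\mathbb Z).\tag{3.1}$$

### Proof of Theorem B(1)

By (3.1) and Lemma 3.1, applied to each component of $C$, it suffices to show that the classes $w_k(V^+)$ have integral lifts. If $M$ is fine, as it is for pairs, this is Theorem C(2).

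In general $M$ has a twisted universal sheaf $\mathcal F$. Since $\mathrm{vd}=2-\chi(F,F)$ is odd, some term $W$ of a locally free resolution of $F$ has $\chi(W^\vee\otimes F)$ odd. The parity of $\chi(W^\vee\otimes F(m))$ is periodic in $m$. So for suitable $m\gg0$, the pushforward of $W^\vee\otimes\mathcal F(m)$ to $M$ is a twisted vector bundle of odd rank $d$.

Its projectivization $\rho:M'\to M$ carries an untwisted family, modelled by $\rho^*V$. By Theorem C(2), the integral Bocksteins of the $w_k(V^+)$ vanish on $M'$. These Bocksteins are 2-torsion, and

$$\rho_*\big(c_{d-1}(T_\rho)\,\rho^*x\big)=d\,x .$$

As $d$ is odd, they vanish on $M$. ∎

**Reduced and localized classes.** Suppose $M$ is fine. Nondegenerate surjective cosections give a splitting $V=V_{\rm red}\perp\mathcal O^k$. The reduced class of [Sa, §5.4] is (3.1) with $V_{\rm red}$ in place of $V$. The Stiefel–Whitney classes are unchanged, so this class also vanishes when its dimension is odd.

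An isotropic cosection is dual to an isotropic section $t$ of $V$ orthogonal to $C$. Suppose the graph of $t$ meets $C$ only over the degeneracy locus. The localized class of [Sa, §5.2] is then the intersection in $V^+$ of the image of $C$ with the graph of $t^+$. This equals $\pm e(V^+,(\tau-t)^+)\cap[C]$. The section $\tau-t$ is isotropic, so this class vanishes in odd dimension by Lemma 3.1.

### Proof of Theorem B(2)

Let $G=(\mathbb Z/2)^2$. The Godeaux–Serre construction [AH, Prop. 6.6] gives a smooth projective fourfold $\tilde M$ with a free $G$-action such that, for $M=\tilde M/G$, the map

$$\mathbb F_2[x,y]=H^*(BG,\mathbb Z/2)\to H^*(M,\mathbb Z/2)$$

is injective in degrees at most 3. Let $R$ be the sum of the three nontrivial real characters of $G$. It is an oriented orthogonal representation.

The derived scheme $(T^*[-2]\tilde M\times R_{\mathbb C}[-1])/G$ is oriented and $(-2)$-shifted symplectic, with $\mathrm{vd}=8-3=5$. In (3.1), $V^+$ is the flat bundle associated with $R$, and $C$ is the zero section. The virtual class therefore reduces mod 2 to $xy(x+y)\cap[M]\ne0$. ∎

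## 4. A hyperkähler fourfold with an involution

Let $E=\mathbb C/\mathbb Z[i]$ and $\kappa=(1+i)/2\in E$. Then $2\kappa=0$ and $\ker(1+i)=\{0,\kappa\}$.

We identify Néron–Severi classes on $E^2$ with Hermitian forms. The pullback of a point under a homomorphism $f:E^2\to E$ has class $|f|^2$.

**Proposition 4.1.** *There are a projective irreducible symplectic fourfold $K$, an anti-symplectic involution $g$ of $K$, and a smooth divisor $D\subset K$ with the following properties.*

1. *$D$ is a $\mathbb P^1$-bundle $\pi:D\to\Sigma$ over $\Sigma=E^2$. It meets $gD$ transversally along a section of $\pi$, which we identify with $\Sigma$.*
2. *In coordinates $(t,u)$ on $\Sigma$, we have $g(t,u)=(t,\,(1+i)t-u+\kappa)$.*
3. *The line bundle $N=\mathcal O(gD)|_\Sigma$ has class $9n$, where $n=|t-u|^2-|u|^2$.*

The proof takes five steps.

### Step 1. The moduli space and the involution

Let $A=E^2$, with coordinates $(x,y)$, and let $\sigma(x,y)=(y,x)$. The group $\mathrm{NS}(A)$ consists of the forms

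$$(a,c,b)=a|x|^2+c|y|^2+2\,\mathrm{Re}(bx\bar y),\qquad a,c\in\mathbb Z,\quad b\in\mathbb Z[i].$$

The intersection product is $ac'+a'c-2\,\mathrm{Re}(b\bar b')$. Effective classes are positive semidefinite. Put

$$\ell=|x|^2+|y|^2+|x+y|^2=(2,2,1),\qquad \ell^2=6.$$

Let $M_A$ be the moduli space of stable one-dimensional sheaves on $A$ with $c_1=\ell$ and $\chi=1$. For any polarization, a one-dimensional sheaf with $\chi=1$ is stable exactly when all its proper subsheaves have $\chi\le0$. There are no strictly semistable sheaves.

By Mukai [Mu], $M_A$ is a smooth projective symplectic variety of dimension 8. Let $\hat F$ denote the Fourier–Mukai transform of $F$. By Yoshioka [Yo, Thms. 0.1, 0.2], the map

$$\mathfrak a(F)=(\det\hat F,\det F)$$

is an Albanese map for $M_A$. Its fibres are irreducible symplectic fourfolds of generalized Kummer type, with the restriction of Mukai's form.

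Let $\mathcal P=\mathcal O(\{x=y\}-\{x=0\}-\{y=0\})$ be the Poincaré bundle. Write $\mathcal P(f,h)$ for its pullback along two maps $f,h$ to $E$. This is symmetric and biadditive in $f,h$, and $\mathcal P(if,ih)\cong\mathcal P(f,h)$. For homomorphisms $f,h$, its class is $-2\,\mathrm{Re}(f\bar h)$. Define

$$Y=\mathcal P(ix,y),\qquad \Psi(F)=\sigma^*F\otimes Y.$$

We have $\sigma^*Y=\mathcal P(x,iy)=\mathcal P(ix,-y)=Y^{-1}$. Hence $\Psi^2\cong\mathrm{id}$.

We claim that $\Psi$ preserves $M_A$. Let $F'\subset F\in M_A$ have class $(a,c,b)$. Both $(a,c,b)$ and $(2-a,2-c,1-b)$ are semidefinite. If $b\notin\mathbb Z$, then

$$ac\ge|b|^2\ge1,\qquad(2-a)(2-c)\ge|1-b|^2\ge1 .$$

This forces $a=c=1$ and $|b|=|1-b|=1$, which is impossible in $\mathbb Z[i]$. So $b\in\mathbb Z$.

Since $Y$ has class $(0,0,-i)$, it is orthogonal to $\sigma^*c_1(F')$. Thus $\chi(\Psi F')=\chi(F')$ for every $F'\subset F$, and the claim follows.

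So $\Psi$ is a regular involution of $M_A$. Tensoring by a line bundle preserves Mukai's pairing $\mathrm{Ext}^1\times\mathrm{Ext}^1\to H^2(\mathcal O_A)$, while $\sigma$ acts on $H^2(\mathcal O_A)$ by $-1$. Hence $\Psi$ is anti-symplectic.

### Step 2. Sheaves on three elliptic curves

Write $P_u=\mathcal O_E([u]-[0])$. Consider the following sheaves on $A$:

- $G_1(t_1,u_1)$ is $P_{u_1}$ on $C_1=\{x=t_1\}$, using the coordinate $y$.
- $G_2(t_2,u_2)$ is $P_{u_2}$ on $C_2=\{y=t_2\}$, using the coordinate $x$.
- $G_3(z)$ is $\mathcal O_{C_3}(z)$, where $z=(z_1,z_2)$, $s=z_1+z_2$ and $C_3=\{x+y=s\}$.

They are stable, with Euler characteristics $0,0,1$. For $j\ne k$, the curves $C_j$ and $C_k$ meet transversally in one point, so

$$R\mathrm{Hom}(G_j,G_k)=\mathbb C[-1].\tag{4.1}$$

This includes the case in which all three curves pass through one point.

Let $G$ and $Q$ be stable one-dimensional sheaves with $\chi(G)=0$ and $\chi(Q)=1$. Then every nonsplit extension $0\to G\to F\to Q\to0$ is stable. Indeed, a subsheaf with $\chi\ge1$ must surject onto $Q$ and meet $G$ in $0$ or $G$. It therefore splits the extension or equals $F$.

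Let $Q$ be the nonsplit extension $0\to G_2\to Q\to G_3\to0$. Applying the preceding observation twice, every nonsplit extension

$$0\to G_1\to F\to Q\to0\tag{4.2}$$

lies in $M_A$. By (4.1) there is an exact sequence

$$0\to\mathrm{Ext}^1(G_3,G_1)\to\mathrm{Ext}^1(Q,G_1)\to\mathrm{Ext}^1(G_2,G_1)\to0.\tag{4.3}$$

So these extensions form a $\mathbb P^1$.

Call the point of this $\mathbb P^1$ given by the line $\mathrm{Ext}^1(G_3,G_1)$ *special*. It is the unique sheaf that is an extension of $G_3$ by $G_1\oplus G_2$ with both components of the extension class nonzero.

### Step 3. An invariant Albanese fibre

Up to translation and an automorphism of the target, the sheaves (4.2) satisfy

$$\mathfrak a(F)=\big(z+(u_2,u_1),\ (t_1+s,\ t_2+s)\big).$$

The second entry records $\mathcal O(C_1+C_2+C_3)$. For the first, write each $G_j$ in K-theory as $\mathcal O_{C_j}$ plus a zero-cycle. The zero-cycles contribute their sums in $A$. The contribution of $\mathcal O_{C_j}$ is constant, because translation tensors its transform, which has rank zero, by a line bundle.

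Let $K$ be the fibre over $((\kappa,0),(0,0))$. The triples mapping to it form a surface $\Sigma\cong E^2$, parametrized by

$$G_1(t,u),\qquad G_2(t,\,t-u+\kappa),\qquad G_3(u-t,\,-u).\tag{4.4}$$

The restrictions of $Y$ to $C_1$ and $C_2$ are $P_{it_1}$ and $P_{-it_2}$. On $C_3$, with coordinate $x$, its restriction is

$$\mathcal P(ix,s)\otimes\mathcal P(ix,-x)=P_{-is}\otimes P_\kappa .$$

Therefore

$$\Psi G_2(t,u)=G_1(t,u+it),\qquad \Psi G_1(t,u)=G_2(t,u-it),$$

$$\Psi G_3(z)=G_3(z_2-is+\kappa,\ z_1+is+\kappa).$$

Substituting (4.4), we see that $\Psi$ sends the triple with parameter $(t,u)$ to the triple with parameter $(t,(1+i)t-u+\kappa)$, exchanging the first two sheaves. In particular, it sends special sheaves in $K$ to special sheaves in $K$.

Since $K$ is simply connected, $\mathfrak a\circ\Psi$ is constant on $K$. Hence $\Psi(K)=K$. Put $g=\Psi|_K$. It acts on the special sheaves by the formula in (2).

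### Step 4. The divisor

Let $\pi:D\to\Sigma$ be the $\mathbb P^1$-bundle of lines in $\mathrm{Ext}^1(Q,G_1)$. The universal extension gives a morphism $D\to K$.

*This morphism is a closed embedding.* The support of $F$ determines the curves $C_j$. Then $G_1$ is the largest subsheaf of $F$ supported on $C_1$, and $G_2$ is the largest subsheaf of $Q=F/G_1$ supported on $C_2$. Since $G_1$ and $Q$ are simple, $F$ also determines the extension class up to a scalar. So the morphism is injective.

A tangent vector to $D$ gives a first-order deformation of $F$ together with its filtration. Suppose the deformation of $F$ is trivial. Then so is that of the filtration, because $\mathrm{Hom}(G_1,Q)=\mathrm{Hom}(G_2,G_3)=0$. So the vector is tangent to a fibre of $\pi$, and the extension class is constant up to a unit of the dual numbers $\mathbb C[\epsilon]$. The vector is therefore zero.

*The intersection $D\cap gD$ is the special section.* It contains the special section by Step 3. Conversely, a sheaf $F\in D\cap gD$ contains a degree zero line bundle on $C_2$. This subsheaf injects into $Q$ and maps to zero in $G_3$. Comparing Euler characteristics, it maps isomorphically onto $G_2$. So (4.2) splits over $G_2$, and $F$ is special.

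*The intersection is transverse.* A nonzero tangent vector to the fibre of $\pi$ at a special sheaf is an extension $F_\epsilon$ of $Q[\epsilon]$ by $G_1[\epsilon]$. Its class is $e+\epsilon e'$, where $e'$ has nonzero image in $\mathrm{Ext}^1(G_2,G_1)$.

If this vector were tangent to $gD$, the subsheaf $G_2\subset F$ would deform inside $F_\epsilon$. Its image in $Q[\epsilon]$ would be a deformation of $G_2\subset Q$. That image equals $G_2[\epsilon]$, since $\mathrm{Hom}(G_2,G_3)=0$. The extension would then split over $G_2[\epsilon]$, contradicting the choice of $e'$.

This proves (1) and (2).

### Step 5. The normal bundle

Over $\Sigma$, the three families (4.4) are given by the line bundles

$$\mathcal G_1=\mathcal P(u,y),\qquad\mathcal G_2=\mathcal P(t-u+\kappa,x),\qquad\mathcal G_3=\mathcal O(\{x=u-t\})$$

on the respective universal curves. These curves have trivial normal bundles in $A\times\Sigma$. They meet along the sections

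$$m_{12}=(t,t),\qquad m_{13}=(t,-2t),\qquad m_{23}=(-2t,t).$$

Writing $m_{kj}=m_{jk}$, the relative Ext line bundles are therefore

$$L_{jk}:=\mathcal Ext^1(\mathcal G_j,\mathcal G_k)=m_{jk}^*\mathcal G_k\otimes m_{jk}^*\mathcal G_j^{-1}.$$

The universal $Q$ is an extension of $\mathcal G_3$ by $\mathcal G_2\otimes L_{32}^{-1}$. So in the relative version of (4.3), the subbundle is $L_{31}$ and the quotient is $L_{21}\otimes L_{32}$. By transversality,

$$N=N_{\Sigma/D}=L_{21}\otimes L_{32}\otimes L_{31}^{-1}.$$

The three families contribute to $c_1(N)$ as follows.

| Factor | Class |
|---|---|
| $m_{12}^*\mathcal G_1\otimes m_{13}^*\mathcal G_1^{-1}$ | $-6\,\mathrm{Re}(u\bar t)$ |
| $m_{23}^*\mathcal G_2\otimes m_{12}^*\mathcal G_2^{-1}$ | $6\lvert t\rvert^2-6\,\mathrm{Re}(u\bar t)$ |
| $m_{13}^*\mathcal G_3\otimes m_{23}^*\mathcal G_3^{-1}$ | $\lvert 2t-u\rvert^2-\lvert t+u\rvert^2=3\lvert t\rvert^2-6\,\mathrm{Re}(u\bar t)$ |

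The sum is $9(|t|^2-2\,\mathrm{Re}(u\bar t))=9n$. This proves Proposition 4.1. ∎

Direct substitution gives

$$n^2=-2,\qquad g^*n=-n.\tag{4.5}$$

Let $a=[d\,\mathrm{Re}\,u]\in H^1(\Sigma,\mathbb Z)$. The class $n$ is represented by $\{u=t\}-\{u=0\}$. On the second curve $a$ vanishes. On the first, $a=d\,\mathrm{Re}\,t$ and $g^*a=d\,\mathrm{Re}(it)=-d\,\mathrm{Im}\,t$. Hence

$$\int_\Sigma n\cdot a\cdot g^*a=-1.\tag{4.6}$$

This odd number is the source of non-orientability.

## 5. Proof of Theorem A

### The fourfold

The fixed locus of the anti-symplectic involution $g$ is a smooth Lagrangian surface. It is nonempty because $g$ has fixed points on $\Sigma$. Let $p:K'\to K$ be its blowup, with exceptional divisor $R$, and let

$$q:K'\to X:=K'/g .$$

This is the standard Calabi–Yau quotient construction; see [CGM].

The lifted involution fixes exactly $R$. So $X$ is smooth and projective, and $q$ is a flat double cover. The square of the symplectic form is $g$-invariant. Its pullback to $K'$ vanishes simply along $R$, so it descends to a nowhere vanishing form on $X$.

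We have $H^j(\mathcal O_X)=H^j(\mathcal O_K)^g=0$ for $0<j<4$. Finally, $K'$ is simply connected and $g$ has a fixed point, so $X$ is simply connected [Ar].

### The sheaves

For a line bundle $P$ on $\Sigma$, regard $\pi^*P$ as a sheaf $\tilde F_P$ on $K$ supported on $D$. Set

$$F_P=q_*Lp^*\tilde F_P .$$

The fixed locus of $g$ meets $D$ only in the curve $\Sigma^g$. So $D'=p^{-1}(D)$ is an integral Cartier divisor, and $Lp^*\tilde F_P$ is a line bundle on $D'$.

Since $gD\neq D$, the map from $D'$ to $\bar D=q(D')$ is finite and birational. Thus $F_P$ is torsion-free of rank one on the integral divisor $\bar D$. It is therefore stable for every polarization. A Poincaré bundle makes these sheaves into a flat family over each component of $\mathrm{Pic}(\Sigma)$.

**Lemma 5.1.** *There are exact triangles, valid in families,*

$$R\mathrm{Hom}_K(\tilde F_P,\tilde F_{P'})\to R\mathrm{Hom}_X(F_P,F_{P'})\to R\Gamma(\Sigma,N\otimes g^*P^{-1}\otimes P')[-1],\tag{5.1}$$

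$$R\Gamma(\Sigma,P^{-1}\otimes P')\to R\mathrm{Hom}_K(\tilde F_P,\tilde F_{P'})\to R\Gamma(\Sigma,P^{-1}\otimes P')[-2].\tag{5.2}$$

*Proof.* The scheme $K'\times_XK'$ is the union of the diagonal and the graph of $g$, meeting along $R$. This gives a functorial triangle

$$g^*G(-R)\to q^*q_*G\to G$$

for complexes $G$ on $K'$. Take $G=Lp^*\tilde F_P$ and apply $R\mathrm{Hom}(-,Lp^*\tilde F_{P'})$.

Since $Rp_*\mathcal O=Rp_*\mathcal O(R)=\mathcal O_K$, we obtain a triangle with the first two terms of (5.1) and third term $R\mathrm{Hom}_K(g^*\tilde F_P,\tilde F_{P'})$. The derived dual of a line bundle $L$ on $gD$ is $L^{-1}(gD)[-1]$. Transversality of $D$ and $gD$ now gives (5.1).

The local Ext sheaves from $\tilde F_P$ to $\tilde F_{P'}$ are $\pi^*(P^{-1}\otimes P')$ in degree 0, and its twist by $\mathcal O_D(D)=\omega_D$ in degree 1. Since $R\pi_*\mathcal O_D=\mathcal O_\Sigma$ and $R\pi_*\omega_D=\mathcal O_\Sigma[-1]$, this gives (5.2). ∎

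The first homology of each component of $\mathrm{Pic}(\Sigma)$ is $H^1(\Sigma,\mathbb Z)$. Let $\lambda$ be a loop corresponding to the class $a$ in (4.6).

**Proposition 5.2.** *On every component of $\mathrm{Pic}(\Sigma)$, the family $F_P$ satisfies $\langle w_1,\lambda\rangle=1$.*

*Proof.* We use (2.1). Put $c=c_1(P)$, and let $\theta,\theta'$ be the degree one generators on the two factors of $\lambda\times\lambda$. The two universal line bundles have classes $c+a\theta$ and $c+a\theta'$.

We have $\mathrm{ch}(P^{-1}\otimes P')=1+a(\theta'-\theta)$, which has no $\theta\theta'$ term. So (5.2) contributes nothing to $\langle c_1(\mathbb E),\lambda\times\lambda\rangle$.

By Riemann–Roch, the last term of (5.1) contributes, up to sign,

$$\int_\Sigma(9n+c-g^*c)\,a\,g^*a=-9+2\int_\Sigma c\,a\,g^*a .$$

Here we used (4.6) and $g^*(a\,g^*a)=-a\,g^*a$. This integer is odd. ∎

### Part (1)

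Let $B$ be the component of $\mathrm{Pic}(\Sigma)$ with $c_1=-4n$. By (4.5), the line bundle in (5.1) then has class $n$. Since $n^2=-2$, its only cohomology is a one-dimensional $H^1$.

Lemma 5.1 now gives $\mathrm{Hom}(F_P,F_{P'})=0$ for distinct $P,P'\in B$. Together with Serre duality, it also gives

$$\dim\mathrm{Ext}^j(F_P,F_P)=1,2,3,2,1\qquad(j=0,\dots,4).$$

So $B$ maps injectively to the moduli scheme of stable sheaves, whose tangent spaces along the image have dimension two. The moduli scheme is therefore smooth there, and the image is a connected component. By Zariski's main theorem, this component is isomorphic to $B$. It is non-orientable by Proposition 5.2.

By Lemma 5.1, the obstruction bundle is an extension

$$0\to W\to\mathrm{Ob}\to\eta\to0,$$

where $\eta$ is a line bundle and $W$ is an extension of $\mathcal O$ by $\mathcal O$. Thus $\eta\cong\det\mathbb E|_\Delta$ and $\eta^2\cong\mathcal O$. On the projective variety $B$, a trivialization of $\eta$ could be rescaled to an orientation. Hence $\eta\not\cong\mathcal O$.

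It follows that $H^*(B,\eta)=0$, so $\mathrm{Ob}=W\perp\eta$. The rank two orthogonal bundle $W$ has trivial determinant, so it is the sum of its two isotropic line subbundles. Being an extension of $\mathcal O$ by $\mathcal O$, it is trivial. ∎

*Remark.* After removing the trivial summand, the real obstruction bundle is the nontrivial line bundle $\eta^+$. Its mod 2 Euler class gives a nonzero element of $H_3(B,\mathbb Z/2)$. So the vanishing of odd-dimensional reduced classes in §3 fails without orientability.

### Parts (2) and (4)

Let $\mathcal F$ be the family $F_P$ with $P=u^*\mathcal O_E(-[e])$, parametrized by $e\in E$. Since $a$ is pulled back along $u:\Sigma\to E$, the class $\lambda$ comes from a loop in $E$, which we also call $\lambda$. Thus $\langle w_1(\mathcal F),\lambda\rangle=1$. This loop can be moved into any dense Zariski open subset of $E$.

Let $Z\subset X\times E$ be the reduced image of $D'$ under $f=(q,\,u\circ\pi\circ p)$. It is integral and dominates $E$, so it is flat over $E$. There is an exact sequence

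$$0\to\mathcal F\to q_*\mathcal O_{D'}\boxtimes\mathcal O_E\to f_*\mathcal O_{D'}\to0.$$

Since $f$ is birational onto $Z$, it gives

$$\mathrm{ch}_2(\mathcal F)/\lambda=-[Z]/\lambda=\mathrm{ch}_2(I_Z)/\lambda .$$

By Corollary 2.2, the family of ideal sheaves $I_Z$ is non-orientable along $\lambda$. Passing to the trace-free obstruction theory removes a constant summand and does not change $w_1$. So the Hilbert scheme is non-orientable.

A general fibre $Z_e$ is reduced of pure dimension two. Hence $\mathcal O_X\to\mathcal O_{Z_e}$ is stable for each of the pair stability conditions of [BKP], and its associated complex is $I_{Z_e}$. This proves (2).

For any perfect complex $G$, the family $G\oplus\mathcal F_e\oplus\mathcal F_0[1]$ is non-orientable by Corollary 2.2. Its member at $e=0$ is connected to $G$ through the complexes $G\oplus\mathrm{Cone}(z\cdot\mathrm{id}_{\mathcal F_0})$, for $z\in\mathbb C$. This proves (4). ∎

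### Part (3)

We use elementary transformations, in the manner of Maruyama. Fix a polarization $H$ and $r\ge4$. Put $F=\mathcal F_0$ and $\delta=H^3\cdot\bar D$. For $m\gg0$, let $\phi:\mathcal O_X^r\to F(m)$ be general, and let $V=\ker\phi$.

*The sheaf $V$ is a vector bundle.* The sheaf $F(m)$ is globally generated. Its fibres have dimension at most two, with equality only on a set of dimension at most two. At a point with fibre dimension $k\in\{1,2\}$, failure of $r$ sections to generate is a condition of codimension $r-k+1$. Since $r>3$ and $r-1>2$, the map $\phi$ is surjective.

The sheaf $F$ is the finite flat pushforward of a line bundle on a Cartier divisor, so it has projective dimension one. Hence $V$ is locally free, of rank $r$ and degree $-\delta$.

*The bundle $V$ is slope-stable.* Suppose $W\subset V$ is saturated, has rank $0<k<r$, and has slope at least $-\delta/r$. Let $\tilde W$ be its saturation in $\mathcal O^r$. Then $\tilde W/W\subset F(m)$. If this quotient were nonzero, we would have $\deg W=\deg\tilde W-\delta\le-\delta$, a contradiction.

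So $\mathcal O^r/W$ is torsion-free of degree at most $\delta$. By Grothendieck's lemma [HL, Lemma 1.7.9], such quotients are parametrized by a scheme of finite type, which is independent of $m$. Let $d$ be its dimension.

Fix one such $W$. At the generic point of $\bar D$ it is a nonzero subbundle of $\mathcal O^r$, so some coordinate projection $W\to\mathcal O$ is surjective there. The maps $\phi$ that kill $W$ therefore form a linear subspace of $H^0(F(m))^r$ that meets the corresponding summand only in zero. This subspace has codimension at least $h^0(F(m))$. Once $h^0(F(m))>d$, a general $\phi$ kills no such $W$, and $V$ is stable.

*The family.* For $m\gg0$ and a sufficiently negative line bundle $L$ on $E$, the map $\phi$ extends to a map

$$\mathcal O_X^r\boxtimes L\to\mathcal F(m)$$

on $X\times E$. Let $\mathcal V$ be its cone, shifted by $[-1]$. Over a dense open subset of $E$, this is a family of slope-stable bundles of rank $r$.

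Since $b_1(X)=0$, twisting by $\mathcal O(m)$ does not change $\xi_2$. So $\mathrm{ch}_2(\mathcal V)/\lambda=-\mathrm{ch}_2(\mathcal F)/\lambda$. By Corollary 2.2, this family is non-orientable. This completes the proof of Theorem A. ∎
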